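\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\pionealg}{\pi_1^{\mathrm{alg}}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\title[On the algebraic fundamental group of open surfaces]
{On the algebraic fundamental group of open surfaces with $e>2(K+D)^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,D)$ be a minimal complex log surface of general type, and set $U=X\setminus D$ and $L=K_X+D$. We show that:
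\begin{itemize}
\item If $e(U)>2L^2$, then $\pionealg(U)$ is finite or commensurable with the fundamental group of a curve. For $D=0$ this is Reid's conjecture on surfaces with $K^2<4\chi$.
\item If $e(U)>\frac{2(k+1)(k+2)}{k^2}L^2+C_k$, where $C_k$ depends only on $k$, then $X$ is fibred by curves of $L$-degree less than $k$.
\item The coefficients of $L^2$ in both statements are optimal.
\end{itemize}
Both results rest on a Severi inequality for surfaces with large Seshadri constant, which we derive from Green's conjecture for curves of maximal gonality.
\end{abstract}
\maketitle

\section{Introduction}

In terms of Chern numbers, Noether's inequality for a minimal surface $S$ of general type reads
$$e(S)\le 5K_S^2+36.$$
Reid made two conjectures on the surfaces with $e(S)>2K^2_S$, that is, with $K_S^2<4\chi(S)$. The first predicts that $\pionealg(S)$ is finite or commensurable with the fundamental group of a curve (\cite[Conjecture 4]{reid1}). The second predicts that there are numbers $a_g$ increasing to $4$, and numbers $b_g$, such that $K^2_S\le a_g\chi(S)-b_g$ forces a pencil of curves of genus at most $g$ (\cite[(0.0)]{reid2}).

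The closest results in the literature are the following.
\begin{itemize}
\item[(I)] The first conjecture holds if $S$ has an irregular \'etale cover. This follows from Pardini's proof of the Severi inequality \cite{severi} and from Xiao's work on fibrations of low slope \cite{xiao}.
\item[(II)] It holds if $K_S^2<3\chi(S)$, by work of Horikawa and Reid (\cite{horikawa}, \cite{reid1}). In this range Castelnuovo's inequality also provides pencils of small genus.
\item[(III)] Mendes Lopes and Pardini \cite{mp} bound the order of $\pionealg(S)$ by $9$ when $K^2_S<3\chi(S)$ and $S$ has no irregular \'etale cover. They ask whether the group is still finite for $K^2_S=3\chi(S)$, and for $K^2_S<4\chi(S)$.
\end{itemize}
For quasi-projective surfaces, inequalities among the logarithmic invariants go back to Sakai \cite{sakai}; see \cite{pt} for recent work based on the quasi-Albanese map.

\medskip

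Here we prove both conjectures in the setting of quasi-projective surfaces. A {\em minimal log surface of general type} is a pair $(X,D)$, with $X$ a smooth projective surface and $D$ a reduced nodal curve, possibly empty, such that $L:=K_X+D$ is nef and big and $LE>0$ for every $(-1)$-curve $E$. We write $U:=X\setminus D$. The logarithmic Chern numbers of the pair are $L^2$ and the topological Euler number $e(U)$.

\begin{thm}\label{main}
Let $(X,D)$ be a minimal log surface of general type with $e(U)>2L^2$.

Then either $\pionealg(U)$ is finite, or there are an \'etale cover $U'\to U$ and a morphism of $U'$ onto a smooth quasi-projective curve $B$ which induces an exact sequence
$$1\to H\to\pionealg(U')\to\pionealg(B)\to1$$
with $H$ finite.
\end{thm}

In particular, a minimal surface of general type with $K^2<4\chi$ and no irregular \'etale cover has finite algebraic fundamental group, which answers the questions in (III).

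The constant $2$ cannot be lowered. Let $X$ be a double plane branched on a smooth curve of degree $2m$, and let $D$ be the preimage of three general lines. Then $e(U)=4m^2=2L^2$. Since $U$ is finite over $(\C^*)^2$, the fundamental group of every curve in $U$ has infinite image in $\pionealg(U)$.

Theorem \ref{main} is deduced from a statement on pencils. For $k\ge1$ set
$$c_k:=\frac{2(k+1)(k+2)}{k^2}.$$
This sequence decreases from $12$ to $2$.

\begin{thm}\label{pencil}
For every integer $k\ge1$ there is a constant $C_k$ with the following property. If $(X,D)$ is a minimal log surface of general type and
$$e(U)>c_kL^2+C_k,$$
then $X$ has a fibration whose general fibre $F$ satisfies $0<LF<k$.

For no $k$ can $c_k$ be replaced by a smaller number.
\end{thm}

For $k=1$ this is a logarithmic Noether inequality $e(U)\le12L^2+C_1$ with optimal slope. The numbers $c_k$ are larger than their analogues for compact surfaces: for $D=0$ the proof gives Reid's second conjecture with $a_g=4g/(g+1)$.

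The main step is a Severi inequality with no assumption on the irregularity. We write $\si(L)\ge\si$ if $LC\ge\si\mult_xC$ for every curve $C$ and every point $x$ outside a countable union of curves.

\begin{thm}\label{sev}
For every $\eps>0$ there is a number $\si$ with the following property. Let $X$ be a smooth projective surface and let $D\ge0$ be a divisor such that $L=K_X+D$ is nef and big and $\si(L)\ge\si$. Then
$$\vol(K_X)\ge4\chi(X)-\eps L^2.$$
\end{thm}

As in \cite{reid2}, we look at the finite set cut out by two canonical curves, but we study it by means of Koszul maps. By the residue theorem, the images of the two middle Koszul maps are orthogonal on this set, and this produces the factor $4$ provided that the maps are almost injective. To prove that they are, we degenerate $H^0(K_X)$ to a space of monomials and compare the latter with the theta functions on one abelian surface. There the required bound follows from theorems of Voisin \cite{voisin}, Hirschowitz--Ramanan \cite{hr} and Knutsen--Lelli-Chiesa--Mongardi \cite{klm}. The link between \'etale covers and large Seshadri constants was pointed out in \cite{dd}.

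The method has two limits. It gives no information on the topological fundamental group beyond its finite quotients, and the constants $C_k$ and $\si$ are not explicit.

\medskip

{\bf Notation and conventions.} The ground field is $\C$. \'Etale covers are finite and connected. A fibration of a projective surface is a morphism with connected fibres onto a smooth curve. We write $K$, $\chi$, $p_g$, $q$ for the usual invariants of $X$, and $\vol(K)$ for the volume of $K$, which is $P^2$ if $X$ is not ruled and $P$ is the pull back of the canonical class of the minimal model.

\section{The proof of Theorem \ref{main}}

In this section we take Theorem \ref{pencil} for granted. First we check that our class of surfaces is closed under \'etale covers.

\begin{lem}\label{cover}
Let $(X,D)$ be a minimal log surface of general type and let $\pi\colon U'\to U$ be an \'etale cover of degree $d$.

Then $U'=X'\setminus D'$ for a minimal log surface of general type $(X',D')$ such that $L'=K_{X'}+D'$ and $L$ have the same pull back to a resolution of $\pi\colon X'\dashrightarrow X$. In particular $L'^2=dL^2$, and $L'C=L\,\pi_*C$ for every irreducible curve $C$ meeting $U'$.
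\end{lem}
\begin{proof}
The normalization of $X$ in $U'$ has only Hirzebruch--Jung singularities, which lie over the nodes of $D$ (\cite[III.5]{bhpv}). Let $X'$ be its minimal resolution and $D'$ the reduced preimage of $D$. The map $X'\to X$ is locally toric, so $D'$ is nodal and $L'=\pi^*L$.

Let $E$ be a $(-1)$-curve with $L'E=0$. If $E\subset D'$, then $E$ meets the rest of $D'$ in two points. Contracting $E$ keeps $U'$ unchanged and the boundary nodal, and $L'$ is the pull back of the new log canonical class. We contract such curves as long as possible.

It remains to exclude $E\not\subset D'$. In this case $D'E=1$, so $E\cap U'$ is affine. Since $U'\to U$ is finite, the curve $C=\pi(E)$ meets $D$ and is not contained in it. We have $LC=0$, hence $C^2<0$ by the index theorem and $KC=-DC<0$. So $C$ is a $(-1)$-curve, against the minimality of $(X,D)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
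Assume that $\pionealg(U)$ is infinite and choose $k$ with $c_kL^2<e(U)$. Both Chern numbers are multiplied by the degree in an \'etale cover. So by Lemma \ref{cover} there is an \'etale cover $U_1=X_1\setminus D_1$ with
$$e(U_1)>c_kL_1^2+C_k,\qquad L_1^2>2k^2,$$
and the same inequalities hold for every \'etale cover of $U_1$. By Theorem \ref{pencil} there is a fibration $f_1$ of $X_1$ whose general fibre $F_1$ has $L_1F_1<k$.

Let $U_2\to U_1$ be a Galois \'etale cover with group $G$. Then $X_2$ has a fibration with general fibre $F_2$ such that $L_2F_2<k$. The image $C$ of $F_2$ in $X_1$ moves in a family and satisfies $L_1C<k$. If $CF_1>0$, the index theorem gives
$$2L_1^2\le L_1^2(C+F_1)^2\le(L_1C+L_1F_1)^2<4k^2,$$
which is impossible. So $C$ is a general fibre of $f_1$, and the map $F_2\to C$ has degree $L_2F_2/L_1C<k$. This degree is the order of the image of $\pi_1(F_1\cap U_1)$ in $G$. Since $G$ is arbitrary, the image $H$ of $\pionealg(F_1\cap U_1)$ in $\pionealg(U_1)$ has order less than $k$.

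Give the curve $B_1=f_1(U_1)$ the orbifold structure in which the order of a point is the greatest common divisor of the multiplicities of its fibre in $U_1$. Then $H$ is normal and $\pionealg(U_1)/H$ is the profinite completion of the orbifold fundamental group of $B_1$ (cf. \cite{cko}). This group is infinite, so $B_1$ has a finite orbifold cover by a smooth curve $B$ with no orbifold points. The normalization $U'$ of $U_1\times_{B_1}B$ is the \'etale cover of $U_1$ defined by the preimage of $\pionealg(B)$, and it has the required property.
\end{proof}

\section{The proof of Theorem \ref{pencil}}

In this section $(X,D)$ is a minimal log surface of general type, and we take Theorem \ref{sev} for granted. If $D$ has $\nu$ nodes, then $e(D)=\nu-LD$. Since $LD=L^2-KL$, Noether's formula gives
\begin{equation}\label{euler}
e(U)\le12\chi+L^2-K(K+L).
\end{equation}

\begin{lem}\label{adjoint}
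Either $K+L$ is nef, or $e(U)\le2L^2+6$.
\end{lem}
\begin{proof}
Suppose that $K+L$ is not nef. Since $L$ is nef, the cone theorem gives a $K$-negative extremal ray on which $K+L$ is negative. By minimality the ray is not spanned by a $(-1)$-curve. So there are two cases.

If $X=\pp^2$ and $L$ has degree $1$ or $2$, then (\ref{euler}) gives $e(U)\le7$ or $e(U)\le 13$ respectively. Otherwise $X$ is a $\pp^1$-bundle and $L$ has degree $1$ on the fibres. Then $K^2=8\chi$ and $KL=-L^2-2\chi$, so $e(U)\le2L^2+6\chi\le2L^2+6$.
\end{proof}

The next lemma uses only that $L$ is nef and big and that $L-K$ is effective.

\begin{lem}\label{pg}
One has $p_g\le L^2+2$.
\end{lem}
\begin{proof}
We may assume $p_g\ge2$. Let $N$ be the moving part of the canonical system on a blow up where it is free. Since $L-N$ is effective, $N^2\le LN\le L^2$. If the canonical image is a surface, then $p_g-2\le N^2$. If it is a curve, then $N$ is a sum of at least $p_g-1$ moving curves, so $p_g-1\le LN$.
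\end{proof}

\begin{lem}\label{seshadri}
Let $\si>0$ and assume $L^2\ge2\si^2$. Then either $\si(L)\ge\si$, or $X$ has a fibration whose general fibre $F$ satisfies $LF<\si$.
\end{lem}
\begin{proof}
Suppose that $\si(L)\ge\si$ fails. The Hilbert scheme has countably many components. Hence there are an integer $m\ge1$ and an algebraic family of irreducible curves $C_t$, with points $x_t$ dense in $X$, such that $\mult_{x_t}C_t\ge m$ and $LC_t<\si m$. By the lemma of Ein and Lazarsfeld \cite{el}, such a family satisfies $C_t^2\ge m(m-1)$. By the index theorem $C_t^2<\si^2m^2/L^2\le m^2/2$. So $m=1$ and $C_t^2=0$, and the $C_t$ are the fibres of a fibration.
\end{proof}

The constants $c_k$ come from the following slope inequality.

\begin{lem}\label{slope}
Assume that $K+L$ is nef. Let $f\colon X\to B$ be a fibration with general fibre $F$ of genus $g\ge1$, and set $j:=LF$. Then
$$e(U)\le c_jL^2+4jc_j.$$
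\end{lem}
\begin{proof}
Set $\beta=2g(B)-2$, $K_f=K-\beta F$, $L_f=L-\beta F$ and $\chi_f=\chi-(g-1)\beta/2$. Then (\ref{euler}) becomes
$$e(U)-j\beta\le12\chi_f+L_f^2-K_f(K_f+L_f).$$
Write $K_f=P_f+Z$, where $P_f$ is the pull back of the relative canonical class of the relatively minimal model. The class $P_f$ is nef, and $Z$ is effective and vertical with $P_fZ=0$. Since $Z(K_f+L_f)=Z(K+L)\ge0$, we get
\begin{equation}\label{rel}
e(U)-j\beta\le(12\chi_f-P_f^2)+L_f^2-P_fL_f.
\end{equation}

The class $L_f$ is nonnegative on vertical curves. It is nonnegative on a horizontal component $D_0$ of $D$ as well, because $(K_f+D_0)D_0\ge0$ by the adjunction and Hurwitz formulas. As $L_f=P_f+Z+D$, it follows that
\begin{equation}\label{PL}
0\le P_fL_f\le L_f^2.
\end{equation}

Set $x=(2g-2)/j$ and $y=(4g+2)/j$. We claim that
\begin{equation}\label{xy}
12\chi_f-P_f^2\le y\,(2P_fL_f-xL_f^2).
\end{equation}
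For $g\ge2$, the slope inequality $P_f^2\ge\frac{4(g-1)}g\chi_f$ (\cite{xiao}) bounds the left hand side by $\frac{2g+1}{g-1}P_f^2=\frac yxP_f^2$. Moreover $(P_f-xL_f)F=0$, so $(P_f-xL_f)^2\le0$, and (\ref{xy}) follows. For $g=1$, the canonical bundle formula shows that $P_f$ is numerically $\mu F$ with $\mu\ge\chi_f$, and the right hand side of (\ref{xy}) is $12\mu$.

Combining (\ref{rel}), (\ref{xy}) and (\ref{PL}), we obtain
$$e(U)-j\beta\le(1-xy)L_f^2+(2y-1)P_fL_f\le\max\{1,\,y(2-x)\}\,L_f^2.$$
If $n=DF$, then $y(2-x)=2(j-n+3)(j+n)/j^2$. The two integers in brackets add up to $2j+3$, so $y(2-x)\le c_j$. Therefore
$$e(U)\le c_jL_f^2+j\beta=c_jL^2-(2c_j-1)j\beta,$$
and the statement follows from $\beta\ge-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencil}]
Since $L$ is nef and big, $LF>0$ for every fibration. Assume that $X$ has no fibration with $LF<k$. We have to bound $e(U)-c_kL^2$ from above in terms of $k$.

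By Lemma \ref{adjoint} we may assume that $K+L$ is nef. Then
$$-K(K+L)\le L(K+L)\le2L^2,$$
so $e(U)\le15L^2+36$ by (\ref{euler}) and Lemma \ref{pg}. Hence we may also assume that $L^2$ is larger than any given function of $k$.

Suppose first that $X$ is ruled, so that $\chi\le1$, and set $t=2/k$. If $K+tL$ is not pseudoeffective, then the minimal model program for $K+tL$ contracts $(-1)$-curves until it reaches either a $\pp^1$-bundle with $tLF<2$, or $\pp^2$ with the image of $L$ of degree less than $3/t$. The first outcome gives $LF<k$ and the second gives $L^2<9k^2/4$, so both are excluded. Thus $(K+tL)(K+L)\ge0$, and (\ref{euler}) gives
$$e(U)\le12+(1+2t)L^2\le12+c_kL^2.$$

Suppose now that $X$ is not ruled. Let $\si$ be given by Theorem \ref{sev} for $\eps=(c_k-2)/3$, and assume $L^2\ge2\si^2$. Let $P$ be the pull back of the canonical class of the minimal model of $X$. Then $P^2\le L^2$ and $K(K+L)\ge P(K+L)\ge2P^2$. If $\si(L)\ge\si$, then $12\chi\le3P^2+3\eps L^2$, and (\ref{euler}) gives
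$$e(U)\le P^2+(1+3\eps)L^2\le c_kL^2.$$
Otherwise Lemma \ref{seshadri} gives a fibration with $k\le LF<\si$, and $e(U)\le c_kL^2+48\si$ by Lemma \ref{slope}. This proves the first assertion.

To see that $c_k$ is optimal, let $M$ be a line bundle of degree $m\ge3$ on an elliptic curve, and let $Y=\pp(\OO\oplus M^2)$. Denote by $\Sigma_-$ and $\Sigma_+$ two disjoint sections with $\Sigma_\pm^2=\pm2m$, so that $K_Y=-\Sigma_--\Sigma_+$. Choose a smooth curve $C\in|(k+2)\Sigma_+|$ disjoint from $\Sigma_-$. Let $\pi\colon X\to Y$ be a double cover branched on $C$ if $k$ is even and on $C+\Sigma_-$ if $k$ is odd, and let $D$ be the reduced preimage of $\Sigma_-$.

Then $L$ is numerically $\frac k2\pi^*\Sigma_+$. It vanishes only on the components of $D$, which are elliptic, so $(X,D)$ is minimal of general type. One has
$$L^2=k^2m,\qquad e(U)=-e(C)=2(k+1)(k+2)m=c_kL^2.$$
The fibration induced by the ruling has $LF=k$. Since $L^2>2k^2$, the index theorem shows that there is no fibration of smaller degree. Letting $m\to\infty$ proves the second assertion.
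\end{proof}

{\em Remark.} If $D=0$, then $n=0$ and $j=2g-2$ in Lemma \ref{slope}, and $c_j$ can be replaced by $2+6/j$. So the same proof shows that a minimal surface of general type with $K^2\le\frac{4g}{g+1}\chi-b_g$ has a fibration of genus at most $g$, for a suitable constant $b_g$.

\section{The proof of Theorem \ref{sev}}

Let $V$ be a finite dimensional subspace of a commutative $\C$-algebra $R$, and let $\lambda\colon W\to V$ be a linear map. The Koszul differential $\partial$ of $\bigwedge^\bullet W\otimes R$ is the contraction with $\lambda$. We set
$$Z_p(\lambda):=\ker\Big(\partial\colon\textstyle\bigwedge^pW\otimes V\to\bigwedge^{p-1}W\otimes R\Big).$$
The dimension of $Z_p(\lambda)$ is upper semicontinuous in $\lambda$. Throughout this section we fix an integer $r\ge3$ and assume that
$$\dim W=2r,\qquad p\in\{r-1,r\},\qquad b:=\binom{2r}r.$$
The source of the map above has dimension about $b\dim V$. Our aim is to show that, for $V=H^0(K)$, the kernel is a fraction $O(1/r)$ of it.

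We need the following two results.
\begin{itemize}
\item[(a)] (\cite{voisin}, \cite{hr}) If $C$ is a smooth curve of genus $2r+1$ with no pencil of degree at most $r+1$, then $K_{i,1}(C,K_C)=0$ for all $i\ge r$.
\item[(b)] (\cite{klm}) If $(T,\Theta)$ is a general abelian surface with a polarization of type $(1,2r)$, then a general curve in $|\Theta|$ is Brill--Noether general.
\end{itemize}

\begin{lem}\label{abelian}
Let $(T,\Theta)$ be as in {\rm(b)}, let $R=\bigoplus_iH^0(i\Theta)$, and let $\lambda$ be the identity of $W=V=H^0(\Theta)$. Then $\dim Z_p(\lambda)\le11b$.
\end{lem}
\begin{proof}
Let $s\in W$ be general and let $C$ be its zero locus. The curve $C$ has genus $2r+1$ and $K_C=\Theta|_C$. By (b) it satisfies the hypothesis of (a).

Let $M$ be the kernel of $H^0(K_C)\otimes\OO_C\to K_C$, and set $z_i=h^0(\bigwedge^iM\otimes K_C)$. This is the dimension of the space of Koszul cycles in $\bigwedge^iH^0(K_C)\otimes H^0(K_C)$. By (a), $z_i=\binom{2r+1}{i+1}\le2b$ for $i\ge r$. The bundle $M$ has rank $2r$ and determinant $K_C^{-1}$, so Riemann--Roch and Serre duality give
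$$z_i=z_{2r-i}+2(r-i)\binom{2r}i.$$
Hence $z_{r-1}\le4b$ and $z_{r-2}\le6b$.

Write $W=\C s\oplus W'$, so that $W'$ embeds in $H^0(K_C)$. Restrict the coefficients of an element of $Z_p(\lambda)$ to $C$. The result is of the form $\alpha_1+s\wedge\alpha_2$, where $\alpha_1$ and $\alpha_2$ are cycles in $\bigwedge^pW'\otimes H^0(K_C)$ and $\bigwedge^{p-1}W'\otimes H^0(K_C)$. It vanishes only for elements of $\bigwedge^pW\otimes s$. So $\dim Z_p(\lambda)\le b+z_p+z_{p-1}\le11b$.
\end{proof}

A {\em staircase of width at most $m$} is a subset $A\subset\{0,\dots,m-1\}^2$ which contains, with each of its points, all the points of $\N^2$ with smaller or equal coordinates. We denote by $\C[A]\subset\C[x_1,x_2]$ the span of the monomials $x^a$, $a\in A$.

\begin{prop}\label{monomial}
There is a constant $\gamma_r$ such that, for every staircase $A$ of width at most $m$, some linear map $\lambda\colon W\to\C[A]$ satisfies
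$$\dim Z_p(\lambda)\le b\Big(\frac6r|A|+\gamma_rm\Big),\qquad p=r-1,\,r.$$
\end{prop}
\begin{proof}
We truncate the theta functions of the surface $(T,\Theta)$ of Lemma \ref{abelian}. The estimate is modelled on the easy half of the approximation theorem for $L^2$-Betti numbers (\cite{luck}).

Let $\Lambda=\Z\oplus2r\Z\subset\Z^2$. There is a complex quadratic form $Q$ on $\Z^2$, with positive definite imaginary part, such that a basis of $W=H^0(\Theta)$ is given by the following functions on $(\C^*)^2$:
$$\theta_c=\sum_{a\in c}e_a,\qquad e_a:=e^{\pi iQ(a)}x^a,\qquad c\in\Z^2/\Lambda.$$
Set $f_u=e^{\pi iQ(u)/2}x^u$ and $h(v)=e^{\pi iQ(v)/2}$. The parallelogram law gives
$$e_ae_{a'}=h(a'-a)f_{a+a'},$$
and $h$ has Gaussian decay.

Let $\mathcal H_1$ and $\mathcal H_2$ be the Hilbert spaces with orthonormal bases $(e_a)$ and $(f_u)$, and declare the $\theta_c$ orthonormal in $W$. By the product formula, multiplication by $\theta_c$ is a bounded operator $\mathcal H_1\to\mathcal H_2$. So the Koszul differential is a bounded operator
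$$\mathcal D\colon\textstyle\bigwedge^pW\otimes\mathcal H_1\to\bigwedge^{p-1}W\otimes\mathcal H_2.$$
For $v\in\Lambda$, it intertwines the translation of the indices by $v$ in $\mathcal H_1$ with the translation by $2v$ in $\mathcal H_2$. Hence $\mathcal D^*\mathcal D$ commutes with $\Lambda$. The Fourier transform turns it into a real analytic family of nonnegative Hermitian matrices $S(\xi)$, indexed by the unitary characters $\xi$ of $\Lambda$.

At the trivial character, $S=\mathcal D_0^*\mathcal D_0$, where $\mathcal D_0$ is the map induced by $\mathcal D$ from $\Lambda$-periodic to $2\Lambda$-periodic sequences. The $\Lambda$-periodic combinations of the $e_a$ are the theta functions, so $\mathcal D_0$ is the Koszul map of Lemma \ref{abelian}. By analyticity, $\dim\ker S(\xi)\le11b$ for almost all $\xi$. We can therefore fix $\eta>0$ such that the average over $\xi$ of the number of eigenvalues of $S(\xi)$ in $[0,\eta]$ is at most $12b$.

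Let $E$ be the spectral projection of $\mathcal D^*\mathcal D$ for $[0,\eta]$. For a finite set $A'\subset\Z^2$, let $\Pi_{A'}$ be the orthogonal projection onto $\bigwedge^pW\otimes\langle e_a:a\in A'\rangle$. If $A'$ is a fundamental domain of $\Lambda$, then $\Tr(\Pi_{A'}E)$ is the average just considered. The staircase $A$ is covered by at most $|A|/2r+m$ vertical segments of length $2r$, so
\begin{equation}\label{trace}
\Tr(\Pi_AE)\le12b\Big(\frac{|A|}{2r}+m\Big).
\end{equation}

Now define $\lambda(\theta_c)=\sum_{a\in c\cap A}e_a$, and let $\mathcal D_A$ be the corresponding Koszul map, extended by zero on the kernel of $\Pi_A$. The rows and columns of $A$ are intervals, and there are at most $m$ of each. So for $v\in\Z^2$ at most $(|v_1|+|v_2|)m$ points $a\in A$ have $a+v\notin A$. In the Hilbert--Schmidt norm this gives
\begin{equation}\label{HS}
\|\mathcal D\Pi_A-\mathcal D_A\|^2\le b\sum_{a\in A,\ a'\notin A}|h(a'-a)|^2\le bm\sum_{v\in\Z^2}(|v_1|+|v_2|)\,|h(v)|^2.
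\end{equation}

Let $\Pi\le\Pi_A$ be the orthogonal projection onto $Z_p(\lambda)$. We have $\mathcal D_A\Pi=0$ and $1\le E+\eta^{-1}\mathcal D^*\mathcal D$. Hence
$$\dim Z_p(\lambda)\le\Tr(\Pi E)+\eta^{-1}\|\mathcal D\Pi\|^2\le\Tr(\Pi_AE)+\eta^{-1}\|\mathcal D\Pi_A-\mathcal D_A\|^2.$$
The statement follows from (\ref{trace}) and (\ref{HS}), because $Q$ and $\eta$ do not depend on $A$.
\end{proof}

From now on $X$ and $L$ are as in Theorem \ref{sev}, and we assume $p_g\ge2$. Let $X'\to X$ be a blow up on which the moving part $|N|$ of the canonical system is free. We take $V=H^0(X',N)\cong H^0(X,K)$ and $R=\bigoplus_iH^0(X',iN)$.

\begin{cor}\label{general}
If $\si(L)\ge\si$, then a general linear map $\lambda\colon W\to V$ satisfies
$$\dim Z_p(\lambda)\le b\Big(\frac6rp_g+\gamma_r\Big(\frac{L^2}\si+1\Big)\Big),\qquad p=r-1,\,r.$$
\end{cor}
\begin{proof}
Regard $V$ as a space of functions on a coordinate ball of $X$ disjoint from the base locus of $|K|$. Order $\N^2$ by total degree, and then by the first coordinate. Let $o$ be a very general point of the ball, and let $A$ be the set of the least exponents in the Taylor expansions at $o$ of the nonzero elements of $V$. Then $|A|=p_g$.

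Since $o$ is very general, $a\notin A$ if and only if on $V$ the derivative $(\partial/\partial x)^a$ is a combination, with meromorphic coefficients, of the preceding derivatives. Differentiating such a relation shows that the complement of $A$ is stable under adding elements of $\N^2$. Every curve $G\in|K|$ satisfies $\si\mult_oG\le LK\le L^2$. So $A$ is a staircase of width at most $\lfloor L^2/\si\rfloor+1$.

Centre the coordinates at $o$, and choose a basis $(v_a)_{a\in A}$ of $V$ with $v_a=x^a+{}$later terms. For an integer $w>L^2/\si$ the power series
$$v_a^t=t^{-(w+1)a_1-wa_2}\,v_a(t^{w+1}x_1,t^wx_2)$$
have coefficients in $\C[t]$, and $v_a^0=x^a$. For $t\ne0$ their span is the image of $V$ under an automorphism of $\C[[x_1,x_2]]$. Replace $x^a$ by $v_a^t$ in the map given by Proposition \ref{monomial}. By semicontinuity the same bound holds for general $t$, and hence for a general map $W\to V$.
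\end{proof}

The factor $4$ appears in the next step.

\begin{prop}\label{residue}
For a general linear map $\lambda\colon W\to V$ one has
$$p_g-q\le\frac r{4r-2}N^2+\frac2b\big(\dim Z_{r-1}(\lambda)+\dim Z_r(\lambda)\big).$$
\end{prop}
\begin{proof}
Write $W=W_0\oplus\langle w_1,w_2\rangle$ and $s_i=\lambda(w_i)$. By Bertini's theorem, the common zero scheme $\Gamma$ of $s_1$ and $s_2$ consists of $N^2\ge0$ reduced points. These points lie neither on the fixed part of $|K_{X'}|$ nor in the base locus of $\lambda(W_0)$. Trivialize $N$ on $\Gamma$. For $x\in\Gamma$, let $M_x\subset W_0$ be the hyperplane of the elements vanishing at $x$, and let $\iota_x$ be the contraction with the evaluation at $x$. Denote by $I_p$ the image of
$$\textstyle\bigwedge^pW_0\otimes V\to\bigoplus_{x\in\Gamma}\bigwedge^{p-1}M_x,\qquad\alpha\mapsto\partial\alpha|_\Gamma=\big(\iota_x\alpha(x)\big)_x.$$

We first bound $\dim I_p$ from below. There is an exact sequence
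\begin{equation}\label{ci}
0\to\OO_{X'}\to\OO_{X'}(N)^{\oplus2}\to\mathcal I_\Gamma(2N)\to0.
\end{equation}
It shows that $s_1V+s_2V$ has codimension at most $q$ in $H^0(\mathcal I_\Gamma(2N))$. Hence, in the kernel of $\alpha\mapsto\partial\alpha|_\Gamma$, the elements such that
$$\partial\alpha=-s_1\alpha_1-s_2\alpha_2\quad\text{for some}\quad\alpha_1,\alpha_2\in\textstyle\bigwedge^{p-1}W_0\otimes V$$
form a subspace of codimension at most $\binom{2r-2}{p-1}q$.

For such an $\alpha$ we have $s_1\partial\alpha_1+s_2\partial\alpha_2=0$. By (\ref{ci}) twisted by $N$, there is $\alpha_3\in\bigwedge^{p-2}W_0\otimes V$ with $\partial\alpha_1=-s_2\alpha_3$ and $\partial\alpha_2=s_1\alpha_3$, and then $\partial\alpha_3=0$. So
$$\alpha+w_1\wedge\alpha_1+w_2\wedge\alpha_2+w_1\wedge w_2\wedge\alpha_3\in Z_p(\lambda).$$
It follows that
$$\dim I_p\ge\binom{2r-2}pp_g-\binom{2r-2}{p-1}q-\dim Z_p(\lambda).$$
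Adding these inequalities for $p=r-1$ and $p=r$, we obtain
\begin{equation}\label{lower}
\dim I_{r-1}+\dim I_r\ge\frac b2(p_g-q)-\dim Z_{r-1}(\lambda)-\dim Z_r(\lambda).
\end{equation}

Next we bound the same sum from above. Let $\omega\in H^0(K_{X'}-N)$ define the fixed part. Apply the residue theorem (\cite[Ch.~5]{gh}) to the forms $u\omega/s_1s_2$, with $u\in H^0(3N)$. Since $\omega$ has no zero on $\Gamma$, it gives nonzero constants $\kappa_x$ such that
\begin{equation}\label{CB}
\sum_{x\in\Gamma}\kappa_xu(x)=0\qquad\text{for all }u\in H^0(3N).
\end{equation}

Identify $\det M_x$ with $\det W_0\cong\C$ by means of $\iota_x$. The wedge products, weighted by the $\kappa_x$, then define a perfect pairing between $\bigoplus_x\bigwedge^{r-2}M_x$ and $\bigoplus_x\bigwedge^{r-1}M_x$. Let $\alpha\in\bigwedge^{r-1}W_0\otimes V$ and $\alpha'\in\bigwedge^rW_0\otimes V$, and set
$$u=\partial\alpha\wedge\alpha'\in\det W_0\otimes H^0(3N).$$
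Since $\iota_x^2=0$, we have $\iota_xu(x)=(-1)^r\iota_x\alpha(x)\wedge\iota_x\alpha'(x)$. So $I_{r-1}$ and $I_r$ are orthogonal by (\ref{CB}), and therefore
$$\dim I_{r-1}+\dim I_r\le\binom{2r-3}{r-2}N^2=\frac b2\cdot\frac r{4r-2}N^2.$$
Comparing with (\ref{lower}) gives the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sev}]
Assume $\si(L)\ge\si\ge2$. On the blow up of a very general point, with exceptional curve $E$, the class $L-\si E$ is nef. So $L^2\ge\si^2$. If $p_g\le1$, then $4\chi\le8\le8L^2/\si^2$.

If $p_g\ge2$, then Corollary \ref{general} and Proposition \ref{residue} give
$$4\chi\le4+N^2+\frac{N^2}{2r-1}+\frac{96}rp_g+16\gamma_r\Big(\frac{L^2}\si+1\Big).$$
We have $N^2\le\vol(K)\le L^2$, and $p_g\le2L^2$ by Lemma \ref{pg}. So in both cases
$$4\chi\le\vol(K)+\Big(\frac{200}r+\frac{32\gamma_r}\si+\frac8{\si^2}\Big)L^2.$$
Choose first $r$ and then $\si$ so large that the coefficient of $L^2$ is at most $\eps$.
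\end{proof}

\begin{thebibliography}{99}

\bibitem{bhpv} W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\em Compact complex surfaces}, second edition, Springer, 2004.

\bibitem{cko} F. Catanese, J. Keum, K. Oguiso, {\em Some remarks on the universal cover of an open K3 surface}, Math. Ann. {\bf 325} (2003), 279--286.

\bibitem{dd} G. Di Cerbo, L. F. Di Cerbo, {\em On Seshadri constants of varieties with large fundamental group}, arXiv:1411.1033.

\bibitem{el} L. Ein, R. Lazarsfeld, {\em Seshadri constants on smooth surfaces}, Ast\'erisque {\bf 218} (1993), 177--186.

\bibitem{gh} P. Griffiths, J. Harris, {\em Principles of algebraic geometry}, Wiley, 1978.

\bibitem{hr} A. Hirschowitz, S. Ramanan, {\em New evidence for Green's conjecture on syzygies of canonical curves}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 31} (1998), 145--152.

\bibitem{horikawa} E. Horikawa, {\em Algebraic surfaces of general type with small $c_1^2$, V}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 28} (1981), 745--755.

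\bibitem{klm} A. L. Knutsen, M. Lelli-Chiesa, G. Mongardi, {\em Severi varieties and Brill--Noether theory of curves on abelian surfaces}, J. Reine Angew. Math. {\bf 749} (2019), 161--200.

\bibitem{luck} W. L\"uck, {\em Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. {\bf 4} (1994), 455--481.

\bibitem{mp} M. Mendes Lopes, R. Pardini, {\em On the algebraic fundamental group of surfaces with $K^2\le3\chi$}, arXiv:math/0512483.

\bibitem{severi} R. Pardini, {\em The Severi inequality $K^2\ge4\chi$ for surfaces of maximal Albanese dimension}, Invent. Math. {\bf 159} (2005), 669--672.

\bibitem{pt} R. Pardini, S. Tirabassi, {\em Numerical inequalities for quasi-projective surfaces}, arXiv:2603.27596.

\bibitem{reid1} M. Reid, {\em $\pi_1$ for surfaces with small $K^2$}, in Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. {\bf 732}, Springer, 1979, 534--544.

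\bibitem{reid2} M. Reid, {\em Quadrics through a canonical surface}, in Algebraic geometry (L'Aquila, 1988), Lecture Notes in Math. {\bf 1417}, Springer, 1990, 191--213.

\bibitem{sakai} F. Sakai, {\em Semi-stable curves on algebraic surfaces and logarithmic pluricanonical maps}, Math. Ann. {\bf 254} (1980), 89--120.

\bibitem{voisin} C. Voisin, {\em Green's canonical syzygy conjecture for generic curves of odd genus}, Compos. Math. {\bf 141} (2005), 1163--1190.

\bibitem{xiao} G. Xiao, {\em Fibered algebraic surfaces with low slope}, Math. Ann. {\bf 276} (1987), 449--466.

\end{thebibliography}

\end{document}
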